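\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,url}
\numberwithin{equation}{section}

\newtheoremstyle{plaincolon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{plaincolon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\par\noindent{\bf Proof:}\ }{\ $\blacksquare$\par\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lev}{\operatorname{Lev}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
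\renewcommand{\geq}{\geqslant}

\begin{document}

\begin{center}
{\LARGE\bf Entire curves of slow growth\\[2mm] on hyperk\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract}\\
Two points of a complex manifold which lie on an entire curve are at
Kobayashi distance zero. We prove that on almost every simple
hyperk\"ahler manifold, in any deformation class, an arbitrary finite
collection of points and jets is interpolated by an entire curve whose
Nevanlinna characteristic is $O((\log r)^p)$. The exponent depends only on
the manifold. Up to the value of $p$ this is optimal: these manifolds have
no rational curves, and each non-constant entire curve on them grows at
least as fast as $(\log r)^2$. The only hypothesis is a Diophantine
condition on the periods. The first step of the construction does not use
this condition, and shows that the Kobayashi pseudometric vanishes on all
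simple hyperk\"ahler manifolds.
\end{quote}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $M$ be a simple hyperk\"ahler manifold and $d_M$ its Kobayashi
pseudometric. A conjecture of Kobayashi \cite{Ko} predicts that $d_M=0$.
Kamenova, Lu and Verbitsky \cite{KLV} deduced this from the SYZ conjecture
when $b_2(M)\geq 13$, and Kamenova and Lehn \cite{KL} lowered the bound to
$b_2(M)\geq 7$. Proofs of the SYZ conjecture have since been given by
OpenAI \cite{OA1} and by Engel and Mauri \cite{EM}.

The arguments of \cite{KLV} and \cite{KL} pass through semicontinuity, and
do not exhibit a curve joining two given points. One would like to have an
entire curve $f:\C\to M$ through them, and to know how small it can be. The
size of $f$ is measured by its characteristic function
\[
 T_f(r)=\int_0^r\frac{dt}{t}\int_{|z|<t}f^*\omega ,
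\]
where $\omega$ is a K\"ahler form. Rational curves have $T_f(r)=O(\log r)$,
while non-constant entire curves in a torus have $T_f(r)\geq cr^2$. Campana
and Winkelmann \cite{CW} constructed dense entire curves of order zero on
rationally connected manifolds, as limits of rational curves. On K3
surfaces, entire curves through prescribed points are provided by the Oka
property, established for a dense set of periods by Xie and Zhao \cite{XZ}
and in general by OpenAI \cite{OA2}. The Oka property by itself gives no
bound on the growth.

A general hyperk\"ahler manifold contains no compact curves at all. We show
that it nevertheless has entire curves of polylogarithmic growth through
any finite set. Our hypothesis is that the periods of the holomorphic
symplectic form are not too small; we call such manifolds
{\bf Diophantine} (Definition \ref{def:dio}). In each deformation class
they form a set of full measure (Claim \ref{cl:measure}). The results of
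this paper are the following two theorems, of which the first is the main
one.

\begin{theorem}\label{th:main}
Let $M$ be a Diophantine simple hyperk\"ahler manifold. There are numbers
$p$ and $c>0$, depending only on $(M,\omega)$, with the following
properties.
\begin{itemize}
\item[(i)] Prescribe jets of holomorphic maps to $M$, of arbitrary finite
orders, at finitely many points of $\C$. Then there is an entire curve
$f:\C\to M$ with these jets such that
\[ T_f(r)=O\big((\log r)^p\big). \]
\item[(ii)] Every non-constant entire curve $f:\C\to M$ satisfies
$T_f(r)\geq c(\log r)^2$ for all large $r$.
\end{itemize}
\end{theorem}

\begin{pf}
See Subsection \ref{ss:iteration} and Corollary \ref{cor:lower}.
\end{pf}

\begin{theorem}\label{th:all}
The Kobayashi pseudometric vanishes on every simple hyperk\"ahler manifold.
\end{theorem}

\begin{pf}
See Corollary \ref{cor:vanishing}.
\end{pf}

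Neither proof uses Lagrangian fibrations, ergodicity or a bound on $b_2$.
We enlarge a holomorphic disc step by step. The extension theorem of
Section \ref{s:extension} says that, keeping $k$ conditions fixed, one can
multiply the radius by $e^\delta$ at the price of $O(k^2\delta)$ in area.
This bounds the total area only. To obtain a limit, one must also keep the
area from accumulating near the origin. In Section \ref{s:curves} we show
that for a disc of radius $e^L$ and area $A$ it is enough to fix the
potential of the area form at $O(\sqrt{A/L})$ points. The two estimates
combine into a discrete form of the inequality $dA/dL\leq CA/L$, whose
solutions grow as a power of $L$.

An idea taken from earlier work is essential here. It is to sum the second
variations of a disc functional over a holomorphic frame which is unitary
on the boundary. It was used by Du, Guo and Xie \cite{DGX} for Fano
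manifolds, by OpenAI \cite{OA3} to prove that hyperbolic K\"ahler manifolds
are canonically polarized (see also Iwai's exposition \cite{I}), and by Li,
Sun, Wang and Zhou \cite{LSWZ}. The regularity of extremal discs is
obtained in \cite{I,LSWZ} by comparison with concentric subdiscs, and
Lemma \ref{lem:cap} is a localized form of that comparison.

\begin{remark}
Noguchi and Winkelmann \cite[Problem 4.2]{NW} asked whether a projective or
K\"ahler manifold with a non-constant entire curve of order $<2$ must
contain a rational curve. Theorem \ref{th:main} gives K\"ahler
counterexamples in every hyperk\"ahler deformation class.
\end{remark}

\begin{remark}
For a generic complex structure all subvarieties of $M$ are trianalytic
\cite{V}, hence totally geodesic at their smooth points. On such $M$ the
curve of Theorem \ref{th:main} is Zariski dense, provided that the
covariant derivatives of one of the prescribed jets span the tangent space.
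\end{remark}

\begin{remark}
The statement one would hope for is Theorem \ref{th:main}(i) with $p=2$ and
for all complex structures. We do not prove it. Our exponent is not
explicit, and the Diophantine condition, which excludes projective
manifolds, is needed in Lemma \ref{lem:sampling}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Diophantine hyperk\"ahler manifolds}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout the paper $M$ is a {\bf simple hyperk\"ahler manifold}, that is,
a simply connected compact K\"ahler manifold with $H^{2,0}(M)$ spanned by a
symplectic form $\Omega$. We write $n=\dim_\C M$, and take for $\omega$ a
Ricci-flat K\"ahler form. Its holonomy group is $Sp(n/2)$ (\cite{Bea}). In
particular, the metric is not flat, $\Omega$ is parallel, and the holonomy
is transitive on unit tangent vectors. The norm on $TM$ is such that
$f^*\omega$ has density $|f'|^2$ with respect to the Lebesgue measure. Fix
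a norm on $H_2(M,\R)$.

\begin{definition}\label{def:dio}
The manifold $M$ is {\bf Diophantine} if there are $C>0$ and $0<a<1$ such
that
\[ \Big|\int_\alpha\Omega\Big|\geq\exp(-C\|\alpha\|^a) \]
for all non-torsion classes $\alpha\in H_2(M,\Z)$.
\end{definition}

\begin{claim}\label{cl:measure}
Almost every point of the local deformation space of any simple
hyperk\"ahler manifold corresponds to a Diophantine manifold.
\end{claim}

\begin{pf}
By the local Torelli theorem \cite{Bea}, this space is an open piece of a
smooth quadric in $\mathbb PH^2(M,\C)$. Choose $\Omega$ holomorphically on
it. The functions $\int_\alpha\Omega$, with $\alpha\in H_2(M,\R)$ of norm
one, form a compact family of non-zero holomorphic functions. By the
Weierstrass preparation theorem, on a smaller ball the set where one of
them has modulus $<\epsilon$ has measure at most $C\epsilon^c$, with
uniform $C,c>0$. The series $\sum\exp(-c\|\alpha\|^{1/2})$ over the lattice
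converges, and the Borel--Cantelli lemma applies.
\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Holomorphic discs and their potentials}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\D_R=\{|z|<R\}$ and $\D=\D_1$. For a finite effective divisor
$S=\sum n_i[a_i]$ in $\C$, we say that {\bf $f=g$ on $S$} if $f$ and $g$
have the same $(n_i-1)$-jet at each $a_i$. If $P$ is a holomorphic function
near $S$, put $P_*S=\sum n_i[P(a_i)]$. When $f=g$ on $P_*S$, one has
$f\circ P=g\circ P$ on $S$.

\begin{definition}
Let $f:\D_R\to M$ be a holomorphic map with $\Area(f)=\int f^*\omega$
finite, and $G\geq0$ the Green function of $\D_R$, so that
$G(z,0)=\log(R/|z|)$. The {\bf potential} of $f$ is
\[
 U_f(a)=\int\Gamma_a\,f^*\omega,\qquad \Gamma_a(z)=G(z,0)-G(z,a).
\]
\end{definition}

One has $U_f(0)=0$, $\Delta U_f=2\pi|f'|^2$ and $U_f\leq T_f(R)$. By
Jensen's formula, the mean of $U_f$ over the circle $|z|=r$ is $T_f(r)$.

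We shall use three standard facts about holomorphic curves in a compact
K\"ahler manifold.

\begin{theorem}\label{th:gromov} (\cite[Chapters 4 and 5]{MS})
There are $\hbar,C,c>0$ such that the following holds.
\begin{itemize}
\item[(a)] If $f:\D_R\to M$ has area $<\hbar$, then
$|f'(0)|^2\leq CR^{-2}\Area(f)$.
\item[(b)] If $f$ has area $<\hbar$ on an annulus $s<\log|z|<s+t$ with
$t\geq2$, then the image of the middle circle has length at most
$Ce^{-ct}$.
\item[(c)] A sequence $f_i:\D\to M$ of bounded area has a subsequence
which converges, locally uniformly outside a finite set $\Sigma$, to a
holomorphic map $\D\to M$. The set $\Sigma$ can be chosen so that, whenever
$z_i$ tends to a point of $\Sigma$, every limit point of $f_i(z_i)$ lies on
a rational curve. $\blacksquare$
\end{itemize}
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{A logarithmic Schwarz lemma}
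%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A Diophantine manifold has no rational curves, because $\Omega$ vanishes on
holomorphic curves. This observation has a quantitative form.

\begin{proposition}\label{pr:schwarz}
Let $M$ be Diophantine. There is a constant $C$ such that every holomorphic
map $f:\D\to M$ satisfies $\log|f'(0)|\leq C(1+\Area(f))$.
\end{proposition}

\begin{pf}
After rescaling, $f$ is defined on $\D_{e^L}$ and $|f'(0)|=1$, and we have
to bound $L$. Cut the range $(-\infty,L)$ of $\log|z|$ into consecutive
intervals $I_0,\dots,I_q$, each carrying area $\hbar/3$, except that the
last one may carry less. Then $q\leq3\Area(f)/\hbar$. By
Theorem \ref{th:gromov}(a), $I_0\cup I_1\subset(-\infty,C)$.

Suppose that $I_i$ and $I_j$, with $j\geq i+2$, both have length at least
$t$. By Theorem \ref{th:gromov}(b), each of the two annuli contains a
circle whose image bounds a smooth disc of area at most $Ce^{-ct}$. These
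two discs and the part of $f$ between the circles form a cycle, with class
$\alpha$. If $t\geq t_0$, where $t_0$ depends only on $M$, then
\[
 \int_\alpha\omega\geq\frac\hbar6,\qquad \|\alpha\|\leq C(j-i),\qquad
 \Big|\int_\alpha\Omega\Big|\leq Ce^{-ct}.
\]
Increasing $t_0$, we get $j-i\geq ct^{1/a}$ from Definition \ref{def:dio}.
This applies also to $i=0$, since $I_0$ is infinite. Hence at most
$Cq\,t^{-1/a}$ of the intervals $I_2,\dots,I_q$ have length $\geq t$, and
\[
 L\leq C+qt_0+Cq\int_{t_0}^\infty t^{-1/a}\,dt\leq C'(1+q).
\]
\end{pf}

\begin{corollary}\label{cor:lower}
Theorem \ref{th:main}(ii) holds.
\end{corollary}

\begin{pf}
Apply Proposition \ref{pr:schwarz} to large discs centred at a point where
$f'\neq0$. The area of $f$ on $\D_t$ is at least $C^{-1}\log t-O(1)$, and
it remains to integrate.
\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Extension of holomorphic discs}\label{s:extension}
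%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section is devoted to the following theorem. Case (I) will start the
construction, and case (II) will continue it. All discs are rescaled to
$\D$, so enlarging a disc means moving its marked points towards the
origin.

\begin{theorem}\label{th:extension}
Let $M$ be a simple hyperk\"ahler manifold and $0<r_0<1$. There is an
integer $K$, depending only on $(M,\omega)$ and $r_0$, with the following
property. Let $f_0:\D\to M$ be holomorphic, $0<r\leq r_0$ and $\delta>0$.
Let $S$ be a finite effective divisor and $W$ a finite set in $\D_r$. Let
$k$ be an integer such that
\[ k>\deg S+|W|,\qquad \Area(f_0)\leq k^2\log(1/r), \]
and put $m=Kk$. Assume that one of the following holds.
\begin{itemize}
\item[(I)] $W$ is empty, and no rational curve meets $f_0(S)$.
\item[(II)] $M$ has no rational curves, $\delta\leq k$ and
$e^{-k}\leq r\leq m^{-50}$.
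\end{itemize}
Then there are holomorphic maps $f:\D\to M$ and $\iota:\D_r\to\D$, with
$\iota(z)=ze^{-\delta+x(z)}$, such that $f\circ\iota=f_0$ on $S$ and
\[ \Area(f)\leq3\Area(f_0)+m^2(1+\delta). \]
In case (I) one has $|\iota|\leq e^{-\delta/2}$. In case (II) one has
$|x|\leq m^{-4}$ and
\[ |U_f(\iota(a))-U_{f_0}(a)|\leq m^{-2}\quad\text{for all }a\in W. \]
\end{theorem}

In this section $C$ and $c$ denote positive constants depending only on
$(M,\omega)$ and $r_0$. The number $K$ is assumed large, and $o(1)$ denotes
a quantity which tends to $0$ as $K\to\infty$, uniformly in the remaining
data.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{A function on the tangent bundle}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Theorem \ref{th:extension} is false for tori. The holonomy enters its proof
through the next lemma. The Levi-Civita connection writes a tangent vector
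to $TM$ as a pair (horizontal part, vertical part). For a function $\phi$
on $TM$, let $\Lev_v$ be four times its Levi form at $v$, so that $\Lev$
computes the Laplacian of $\phi$ along a holomorphic curve. Let $R$ be the
curvature tensor.

\begin{lemma}\label{lem:phi}
There are a smooth compactly supported function $\phi:TM\to\R$ and $c_0>0$
such that, for $|v|\leq1$ and any orthonormal basis $(v_j)$ of the tangent
space containing $v$,
\[ \sum_j\Lev_v(v_j,0)=|R(v,\bar v)|^2-c_0|v|^4 . \]
\end{lemma}

\begin{pf}
Consider the vector bundle of real polynomials of bidegree $(2,2)$ on the
fibres of $TM$, with the $L^2$ product over the unit spheres. Its parallel
sections are the multiples of $|v|^4$, because the holonomy is transitive
on spheres. By Hodge theory,
$|R(v,\bar v)|^2=c_0|v|^4-\nabla^*\nabla\phi_0$ for a smooth section
$\phi_0$. Pairing with $|v|^4$ gives $c_0>0$, since $R\neq0$. In K\"ahler
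normal coordinates $(z_j)$, with the induced fibre coordinates, the
horizontal Laplacian $-\nabla^*\nabla$ differs at the origin from
$4\sum\partial_{z_j}\partial_{\bar z_j}$ by first order terms with
coefficients $\sum_j\partial_{\bar z_j}\Gamma^i_{jl}$ and their conjugates.
These are components of the Ricci tensor, and vanish. It remains to cut off
$\phi_0$ outside $|v|\leq2$.
\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The extremal problem}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Near $\partial\D$ we use the coordinate $\zeta=s+iy\in\C/2\pi im\Z$ given by
$z=e^{-\zeta/m}$. For a disc $f$ put $g(\zeta)=f(e^{-\zeta/m})$, so that
$g'=-zf'/m$. The {\bf boundary layer} is $\Lambda=\{0<s<5\}$. Integrals of
functions over $\Lambda$ are taken with respect to $ds\,dy$, and those over
$\D$ with respect to the Lebesgue measure in $z$. Fix a smooth function
$\psi(s)$ which is positive on $(2,3)$ and zero elsewhere, and put
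\[ \Phi(f)=\int_\Lambda\psi(s)\,\phi(g'). \]
Then $|\Phi|\leq Cm$.

Let $\kappa\in(0,1)$ be a constant depending only on $(M,\omega)$ and
$r_0$. It is fixed in Lemma \ref{lem:cap}, before $K$ is chosen, and the
constants up to that point do not depend on it. Put
\[
 \eta=K^{-1/2},\qquad\lambda=\kappa m^2,\qquad
 (\epsilon,\beta)=\begin{cases}(0,\,2\lambda)&\text{in case (I)},\\
 (m^{-4},\,m^7)&\text{in case (II)}.\end{cases}
\]
With $\chi(s)=1-(1-s/5)_+^2$, define the weight
\[ w(z)=1+\chi(s)+\epsilon(1-|z|^2). \]
It is a non-increasing function of $|z|$, with values in $[1,3]$, equal to
$1$ on $\partial\D$.

Consider triples $(f,\nu,x)$, where $f:\D\to M$ is a holomorphic map of
finite area, $\nu\in\R$, and $x$ is a bounded holomorphic function on
$\D_r$, with sup norm $\|x\|$. Put $\iota(z)=ze^{-\nu+x(z)}$. The triple is
{\bf admissible} if
\[
 \nu\leq\delta,\qquad \|x\|-\nu\leq\tfrac12\log(1/r),\qquad
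 f\circ\iota=f_0\ \text{ on }S .
\]
The second condition implies $|\iota|\leq\sqrt r$, so $|\iota|\leq m^{-25}$
in case (II). We minimize
\begin{gather*}
 {\cal F}=\int w\,f^*\omega+\eta\Phi(f)-\lambda\nu+\beta\|x\|+\Pi,\\
 \text{where}\quad
 \Pi=\beta\sum_{a\in W}\big(U_f(\iota(a))-U_{f_0}(a)\big)^2 .
\end{gather*}

The minimum is attained. Indeed, along a minimizing sequence the area,
$\nu$ and $\|x\|$ are bounded, and we apply Montel's theorem and
Theorem \ref{th:gromov}(c). The set $\Sigma$ is empty in case (II), and
misses the limit of $\iota(S)$ in case (I). Hence the limit is admissible.
The term $\Phi$ converges by dominated convergence. The term $\Pi$
converges because the Green function vanishes on $\partial\D$. The other
terms are lower semicontinuous.

From now on $(f,\nu,x)$ is a minimizer. Comparison with $(f_0,0,0)$ gives,
for large $K$,
\begin{equation}\label{eq:apriori}
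 \Area(f)+\beta\|x\|+\Pi-\lambda\nu\leq3\Area(f_0)+Cm
 \leq\tfrac14\lambda\log(1/r).
\end{equation}
In particular,
\begin{equation}\label{eq:room}
 \|x\|-\nu\leq\tfrac14\log(1/r),
\end{equation}
and in case (II)
\begin{equation}\label{eq:cube}
 \Area(f)+\beta\|x\|+\Pi\leq m^3 .
\end{equation}
If $\nu=\delta$, all the assertions of Theorem \ref{th:extension} follow
from \eqref{eq:apriori} and \eqref{eq:cube}. The rest of the section proves
that $\nu=\delta$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Regularity in the boundary layer}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{lemma}\label{lem:cap}
If $\kappa$ is small and $K$ is large, then $|g'|\leq1$ on $\Lambda$. In
particular, $f$ is Lipschitz on $\overline\D$.
\end{lemma}

\begin{pf}
We compare $f$ with the disc obtained by removing a small cap. Put
$\tau=(1-z)/(1+z)=\tanh(\zeta/2m)$, and
\[
 E_\rho=\{z\in\D:|\tau|\leq\rho\},\qquad
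 \alpha(\rho)=\rho^{-2}\int_{E_\rho}f^*\omega .
\]
Let $\rho\leq10/m$. The map $\tau\mapsto(\tau-\rho^2/\tau)/(1-\rho^2)$
defines a biholomorphism $h:\D\setminus E_\rho\to\D$, namely
\[ h(z)=z\,\frac{1+u}{1-u},\qquad u=\rho^2/\tau,\quad |u|<\rho . \]
Put $\tilde f=f\circ h^{-1}$ and $\tilde\iota=h\circ\iota$. We estimate the
change of each term of $\cal F$.

Since $\Re u>0$, we have $|h(z)|\geq|z|$. Hence the weighted area drops by
at least $\rho^2\alpha(\rho)$.

The function $\log(h(z)/z)$ is positive and $O(\rho^2)$ at $0$, and on
$|z|\leq\sqrt{r_0}$ it differs from its value at $0$ by $O(\rho^2|z|)$. So
$\tilde\iota$ corresponds to a pair with $\nu-C\rho^2\leq\tilde\nu\leq\nu$
and $\|\tilde x-x\|\leq C\rho^2\sqrt r$. The new triple is admissible by
\eqref{eq:room}, and in both cases $-\lambda\nu+\beta\|x\|$ grows by at
most $C\lambda\rho^2$.

In the coordinate $\zeta$, the map $h$ is
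$\tilde\zeta=\zeta-m\log\frac{1+u}{1-u}$, so $0\leq s-\tilde s\leq40$. With
$D=d\tilde\zeta/d\zeta$, the number $\Phi(\tilde f)$ is the integral of
$\psi(\tilde s)|D|^2\phi(g'/D)\,ds\,dy$ over the complement of the cap.
Only the strip $2\leq s\leq43$, $|y|\leq\pi m$ contributes. There
$|\sinh(\zeta/2m)|\geq c|\zeta|/m$, and both
\[
 s-\tilde s\leq Cm\Re u=\frac{Cm\rho^2\sinh(s/m)}{2|\sinh(\zeta/2m)|^2}
 \quad\text{and}\quad
 D-1=\frac{\rho^2}{(1-u^2)\sinh^2(\zeta/2m)}
\]
are $O(m^2\rho^2/|\zeta|^2)$. As $\phi$ has compact support,
$\big||D|^2\phi(v/D)-\phi(v)\big|\leq C|D-1|$ uniformly in $v$. The cap has
measure $O(m^2\rho^2)$ in $\zeta$. Therefore
$|\Phi(\tilde f)-\Phi(f)|\leq Cm^2\rho^2$.

The term $\Pi$ is present only in case (II). Let $\gamma(z,a)$ be the Green
function of $\D$ minus that of $\D\setminus E_\rho$, the latter extended by
zero. It is non-negative and harmonic in $a\in\D_{1/2}$, and
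$\gamma(z,0)\leq C\rho^2/\max(|\tau|,\rho)$. For $a\in\iota(W)$, Harnack's
inequality gives
\[
 |U_{\tilde f}(h(a))-U_f(a)|\leq C|a|\int\gamma(z,0)\,f^*\omega
 \leq Cm^{-25}\rho^2\int_\rho^\infty\alpha .
\]
By \eqref{eq:cube}, this is less than $1$, and
$\int_{10/m}^\infty\alpha\leq m^4$. So $\Pi$ grows by at most
$\rho^2(1+\int_\rho^{10/m}\alpha)$.

Minimality now gives
$\alpha(\rho)\leq C(\kappa+\eta)m^2+\int_\rho^{10/m}\alpha$, whence
$\alpha(\rho)\leq C(\kappa+\eta)m^2$ by Gronwall's lemma. The cap $E_\rho$
contains the half-disc $|\zeta|<m\rho$, $s>0$, and it can be rotated. Thus,
for $s+iy\in\Lambda$, the area of $g$ on the disc with this centre and
radius $s$ is at most $C(\kappa+\eta)s^2$. For small $\kappa$ and $\eta$,
Theorem \ref{th:gromov}(a) finishes the proof.
\end{pf}

Cut the band $2\leq s\leq3$ into $m$ {\bf boxes}
$Q=[2,3]\times[2\pi l,2\pi(l+1)]$, and put
$Q^+=(1,4)\times(2\pi(l-1),2\pi(l+2))$. By Lemma \ref{lem:cap}, $g$ maps
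discs of a fixed radius in $\Lambda$ into charts of a fixed finite atlas.
Cauchy's estimates give, for any holomorphic section $V$ of $g^*TM$,
\begin{equation}\label{eq:cauchy}
 \sup_Q\big(|V|+|\nabla_\zeta V|\big)\leq C\int_{Q^+}|V| .
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The second variation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By Proposition \ref{pr:frames} from the Appendix, $f^*TM$ has a holomorphic
frame $e=(e_1,\dots,e_n)$ which is orthonormal on $\partial\D$, and its
Gram matrix $H$ has determinant $1$. Hence $\tr H\geq n$, with equality
only where $H$ is the identity. For $\xi\in\C^n$ write
$e\xi=\sum\xi_je_j$.

Let $b$ be the Blaschke product with divisor
$[0]+\iota_*S+\sum_{a\in W}[\iota(a)]$. Its degree is at most $k$. If $f_t$
is a holomorphic deformation of $f$ with initial velocity $V$, then by
\eqref{eq:variations}
\[
 \partial_tU_{f_t}(a)|_{t=0}=\ell_a(V):=-\int_\D\partial_z\Gamma_a\,
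 \langle V,f'\rangle .
\]

\begin{lemma}\label{lem:stability}
Let $\vartheta$ be holomorphic near $\overline\D$ and divisible by $b$,
with $|\vartheta|\leq1$ on $\D$ and $\int_\D|\vartheta'|^2\leq Ck$. Put
\[
 V_j=\vartheta e_j,\qquad \varrho=|\vartheta|^2(\tr H-n),\qquad
 {\cal L}=\sum_j\Lev_{g'}(V_j,\nabla_\zeta V_j),
\]
and ${\cal E}=8\beta\sum_j\sum_{a\in W}|\ell_{\iota(a)}(V_j)|^2$. Then
\begin{equation}\label{eq:stab}
 \frac2{25}\int_\Lambda\varrho+4\epsilon\int_\D\varrho
 \leq Ck+\eta\int_\Lambda\psi{\cal L}+{\cal E},
\end{equation}
and consequently
\begin{equation}\label{eq:stab2}
 \frac1{25}\int_\Lambda\varrho+4\epsilon\int_\D\varrho
 \leq C\eta m+{\cal E}.
\end{equation}
\end{lemma}

\begin{pf}
Deform $f$ along $V_j$ by Proposition \ref{pr:frames}(b), keeping $\nu$ and
$x$. The triples remain admissible, so the Laplacian of $\cal F$ in $t$ is
non-negative at $t=0$. We sum these inequalities over $j$.

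By \eqref{eq:variations}, the weighted area contributes
\[
 \int_\D w\,\Delta\big(|\vartheta|^2\tr H\big)
 =4n\int_\D w|\vartheta'|^2+\int_\D w\,\Delta\varrho .
\]
The first term is at most $Ck$. The function $\varrho$ is continuous,
non-negative and zero on $\partial\D$. So the derivative of its circular
mean is non-positive along some sequence of radii tending to $1$. Green's
formula on these discs gives
\[
 \int_\D w\,\Delta\varrho\leq\int_\D\varrho\,\Delta w
 =-\frac2{25}\int_\Lambda\varrho-4\epsilon\int_\D\varrho .
\]

The curve $t\mapsto g_t'(\zeta)$ in $TM$ is holomorphic, with velocity
$(V_j,\nabla_\zeta V_j)$. Hence $\Phi$ contributes
$\int_\Lambda\psi{\cal L}$.

Let $a\in\iota(W)$. Since $V_j$ vanishes at $0$ and at $a$, the number
$\Delta_tU_{f_t}(a)=\int_\D\Gamma_a\Delta|V_j|^2$ is $2\pi$ times the
difference of the Poisson integrals of $|\vartheta|^2$ at these two points.
It is $O(m^{-25})$, so $\Pi$ contributes at most ${\cal E}+1$. This proves
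\eqref{eq:stab}.

By \eqref{eq:cauchy}, $\int_\Lambda\psi|{\cal L}|\leq
Cm+C\int_\Lambda\varrho$. As $k=\eta^2m$ and $\eta$ is small,
\eqref{eq:stab2} follows.
\end{pf}

We have no a priori bound on the frame inside the disc, so $\cal E$ could
be very large. We remove this term by applying Lemma \ref{lem:stability}
twice.

\begin{lemma}\label{lem:B}
There is a Blaschke product $B$, divisible by $b$, of degree at most $Ck$
and with zeros in $|z|\leq\max(\sqrt{r_0},1/2)$, such that for
$\vartheta=B$
\begin{equation}\label{eq:B}
 \int_\Lambda\varrho+\epsilon\int_\D\varrho\leq C\eta m,\qquad
 \int_\Lambda\psi{\cal L}\geq-C\eta m .
\end{equation}
In case (II), moreover, every bounded holomorphic $\xi:\D\to\C^n$ satisfies
\begin{equation}\label{eq:ell}
 |\ell_a(Be\xi)|\leq Cm^{-20}\|\xi\|_\infty\qquad(a\in\iota(W)).
\end{equation}
\end{lemma}

\begin{pf}
In case (I) we have ${\cal E}=0$, and $B=b$ works. Consider case (II).
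Counting dimensions, we find a polynomial $\theta$ of degree at most $nk$,
with $\max_{\overline\D}|\theta|=1$, such that $\ell_a(\theta be_j)=0$ for
all $j$ and all $a\in\iota(W)$. For $\vartheta=\theta b$ we have
${\cal E}=0$, and \eqref{eq:stab2} gives
\[ \int_\D|\theta b|^2\tr H\leq Cm^5 . \]
Let $b_1$ be the Blaschke product formed with the zeros of $\theta$ in
$|z|\leq1/2$. Comparing linear factors one by one, we get
$|b_1|\leq6^{nk}|\theta|$ on $\D_{1/4}$. Put
\[ B=z^{(2n+1)k}\,b_1\,b^2 . \]
Let $a\in\iota(W)$. From $\Gamma_a=\log|1-a/z|-\log|1-\bar az|$ we see that
$|b\,\partial_z\Gamma_a|\leq C$ on $\D$, and that
$|\partial_z\Gamma_a|\leq Cm^{-25}$ outside $\D_{1/4}$. Since
$k\geq50\log m$,
\[
 \int_{\D_{1/4}}|\partial_z\Gamma_a|^2|B|^2\tr H
 \leq C\,4^{-2(2n+1)k}\,6^{2nk}\,m^5\leq Cm^{-50}.
\]
The Cauchy--Schwarz inequality and \eqref{eq:cube} now give, with
$\varrho=|B|^2(\tr H-n)$,
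\begin{equation}\label{eq:ell0}
 |\ell_a(Be\xi)|\leq Cm^{-23}\|\xi\|_\infty
 \Big(1+\int_\D\varrho\Big)^{1/2}.
\end{equation}
For $\vartheta=B$ we conclude that
${\cal E}\leq\epsilon(1+\int_\D\varrho)$. So \eqref{eq:stab} and
\eqref{eq:stab2} imply \eqref{eq:B}. In particular
$\int_\D\varrho\leq Cm^5$, and \eqref{eq:ell} follows from
\eqref{eq:ell0}.
\end{pf}

On a fixed annulus around $\partial\D$ we have $|B'/B|\leq Ck$. Hence
$|B|=1+o(1)$ for $|s|\leq5$, and \eqref{eq:B} gives
\begin{equation}\label{eq:trace}
 \int_\Lambda(\tr H-n)\leq C\eta m .
\end{equation}
Thus $g^*TM$ is almost flat on most of the layer. The term $\Phi$ was put
into the functional in order to deduce that $g$ is almost constant there.

\begin{lemma}\label{lem:constant}
One has $\int_\Lambda\psi\,|g'|^4=o(1)\,m$.
\end{lemma}

\begin{pf}
Take $\vartheta=B$. By \eqref{eq:B} it suffices to show that
\[ \int_\Lambda\psi\,\big|{\cal L}+c_0|g'|^4\big|=o(1)\,m. \]
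Call a box $Q$ good if $\int_{Q^+}(\tr H-n)\leq\sqrt\eta$. By
\eqref{eq:trace} there are at most $C\sqrt\eta\,m$ other boxes, and by
\eqref{eq:cauchy} and \eqref{eq:trace} they contribute at most
$C\sqrt\eta\,m$.

We claim that the integrand is $o(1)$ on good boxes. Take any sequence of
good boxes with $K\to\infty$, and translate them to one position. After
passing to a subsequence, the maps $g$ converge on $Q^+$ by
Lemma \ref{lem:cap}. So do the sections $V_j=Be_j$, which are holomorphic
and bounded in $L^2$. The convergence is locally uniform with all
derivatives. The Gram matrix of the limit sections has trace $n$ and
determinant $1$, so it is the identity. An orthonormal holomorphic frame is
parallel. Therefore $\nabla_\zeta V_j=0$ and $R(g',\overline{g'})=0$ in the
limit, and Lemma \ref{lem:phi} gives ${\cal L}=-c_0|g'|^4$.
\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
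\subsection{The first variation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now finish the proof of Theorem \ref{th:extension}. Suppose that
$\nu<\delta$. We shall move the marked points inwards, using only the low
frequencies of the dilation field $zf'$.

Write $zf'=e\xi$, where $\xi:\D\to\C^n$ is holomorphic. By
Lemma \ref{lem:cap} and the maximum principle, $|\xi|\leq m$. Decompose
\[ \xi=\xi_0+B\xi_1 \]
in the Hardy space $H^2$, with $\xi_0$ orthogonal to $BH^2$. Then $\xi_0$
is rational, and $\xi_0/B$ is holomorphic on $|z|\geq1$ and vanishes at
infinity. Let $\|\cdot\|_2$ be the norm of $H^2$. The reproducing kernel of
$(BH^2)^\perp$ gives $|\xi_0|^2\leq|B'|\,\|\xi_0\|_2^2$ on $\partial\D$.
Hence $\|\xi_1\|_\infty\leq Cm^{3/2}$.

We claim that
\begin{equation}\label{eq:low}
 \|\xi_0\|_2=o(1)\,m .
\end{equation}
Indeed, $|\xi|^2\leq(\tr H)^{n-1}m^2|g'|^2$, because $\det H=1$. By
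\eqref{eq:trace} and Lemma \ref{lem:constant}, the function
$|\xi|/m\leq1$ is $o(1)$ on all but a proportion $o(1)$ of the band
$2<s<3$. So $\|\xi(qz)\|_2=o(1)m$ for some $q=e^{-s/m}$ with $2<s<3$. On
the other hand, $|B|\leq2$ on $|z|=1/q$, whence
$\|\xi_0(z/q)\|_2\leq2\|\xi_0\|_2$. Now \eqref{eq:low} follows from
\[
 \|\xi_0\|_2^2=\langle\xi,\xi_0\rangle_{H^2}
 =\langle\xi(qz),\xi_0(z/q)\rangle_{H^2}.
\]

Put $V=e\xi_0=zf'-Be\xi_1$. By \eqref{eq:trace} and \eqref{eq:low},
\begin{equation}\label{eq:V}
 \int_\Lambda|V|\leq\Big(\int_\Lambda\tr H\Big)^{1/2}
 \Big(\int_\Lambda|\xi_0|^2\Big)^{1/2}=o(1)\,m^2 .
\end{equation}
Proposition \ref{pr:frames}(c) gives a deformation $f_t$ with velocity $V$
such that $f_t(e^{-t}z)=f(z)$ on the divisor of $b$. The triple
$(f_t,\nu+t,x)$ is admissible for small real $t>0$. Let us differentiate
$\cal F$ at $t=0$.

By \eqref{eq:variations} and Stokes' formula, the derivative of the
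weighted area is at most
\[
 m\int_{\partial\D}|V|+\int_\Lambda\chi'\,|V|\,|g'|
 +2\epsilon\int_\D|V|\,|f'| .
\]
The first two terms are $o(1)m^2$ by \eqref{eq:low} and \eqref{eq:V}. The
third occurs only in case (II). By \eqref{eq:cube} and \eqref{eq:B} it is
at most
\[
 2\epsilon\Area(f)+2\epsilon\|\xi_1\|_\infty
 \Big(\Area(f)\int_\D|B|^2\tr H\Big)^{1/2}\leq Cm^{3/2}.
\]
The derivative of $\Phi$ is $o(1)m^2$ by \eqref{eq:cauchy} and
\eqref{eq:V}. Finally, for $a\in\iota(W)$,
\[
 \frac d{dt}U_{f_t}(e^{-t}a)
 =\int\frac d{dt}\big[\Gamma_{e^{-t}a}(e^{-t}z)\big]\,f^*\omega
 -2\Re\ell_a(Be\xi_1).
\]
The expression in brackets is $\log|1-a/z|-\log|1-e^{-2t}\bar az|$, and its
derivative is $O(m^{-25})$. By \eqref{eq:cube} and \eqref{eq:ell}, the
right-hand side is $O(m^{-18})$. So the derivative of $\Pi$ is $o(1)$.

Altogether $d{\cal F}/dt\leq(o(1)-\kappa)m^2$, which is negative for large
$K$. This contradicts minimality. Hence $\nu=\delta$, and
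Theorem \ref{th:extension} is proved. $\blacksquare$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Entire curves through prescribed points}\label{s:curves}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We represent the prescribed jets by a finite effective divisor $S$ in $\C$
and a holomorphic map $\jmath$ from a neighbourhood of $S$ to $M$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Large discs and the Kobayashi pseudometric}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proposition}\label{pr:start}
Let $M$ be a simple hyperk\"ahler manifold, and assume that no rational
curve meets $\jmath(S)$. There are a neighbourhood $N$ of $S$ and a
constant $C$ with the following property. For every $L\geq1$ there exist
holomorphic maps $f:\D_{e^L}\to M$ and $P:N\to\C$ such that $|P|\leq1$,
$f\circ P=\jmath$ on $S$, and $\Area(f)\leq CL$.
\end{proposition}

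\begin{pf}
Choose a smooth path $[0,1]\to M$ which has the prescribed jets, up to
translation of the variable, at distinct points of $(0,1)$. We can make it
real analytic: embed $M$ real analytically in a Euclidean space,
approximate the path by a polynomial one with the same jets, and project
back to $M$. The path then extends holomorphically to a thin closed ellipse
around $[0,1]$. The Riemann map gives a disc $f_0:\D\to M$ of finite area
and a holomorphic map $P_0:N\to\D_r$, with $r<1$, such that
$f_0\circ P_0=\jmath$ on $S$.

Apply case (I) of Theorem \ref{th:extension} to $f_0$ and the divisor
$(P_0)_*S$, with $\delta=2L$ and with $k$ independent of $L$. Rescale the
resulting disc to radius $e^L$, and put $P=e^L\,\iota\circ P_0$.
\end{pf}

\begin{corollary}\label{cor:vanishing}
On any simple hyperk\"ahler manifold, $d_M=0$.
\end{corollary}

\begin{pf}
If two points lie on no rational curve, Proposition \ref{pr:start} shows
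that their Kobayashi distance is $O(e^{-L})$ for all $L$. Such points are
dense, because a compact K\"ahler manifold with trivial canonical bundle is
not uniruled. It remains to recall that $d_M$ is continuous.
\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Sampling the potential}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A subharmonic function is not bounded above by its values on a finite set,
since it may have a narrow dip at each point of the set. For the potential
of a curve in a Diophantine manifold, Proposition \ref{pr:schwarz} limits
the depth of such dips. Write $D(\zeta,\rho)$ for the disc with centre
$\zeta$ and radius $\rho$.

\begin{lemma}\label{lem:sampling}
Let $M$ be Diophantine, $g:D(\zeta_0,10\rho)\to M$ a holomorphic map, and
$v$ a function with $\Delta v=2\pi|g'|^2$. Let $\varphi$ be a $C^2$
function on this disc with $\rho^2|\nabla^2\varphi|\leq\mu$. If $v-\varphi$
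attains its maximum at $\zeta_0$, then for $|\zeta_1-\zeta_0|\leq\rho$
\[ (v-\varphi)(\zeta_0)\leq(v-\varphi)(\zeta_1)+C(\mu+\mu^2), \]
where $C$ depends only on $(M,\omega)$.
\end{lemma}

\begin{pf}
Rescale to $\rho=1$. Subtracting affine functions, we may assume that
$v(\zeta_0)=0$, $|\varphi|\leq50\mu$ and $v\leq50\mu$. By Jensen's formula,
the area $A$ of $g$ on $D(\zeta_0,5)$ is at most $C\mu$. The function
$50\mu-v$ is non-negative and superharmonic. Its mean over $D(\zeta_0,2)$
is at most $50\mu$, so its mean over $D(\zeta_1,1)$ is at most $200\mu$.
Hence the mean of $v$ over the boundary of the latter disc is at least
$-150\mu$, and
\[
 v(\zeta_1)\geq-150\mu-J,\qquad
 J=\int_{D(\zeta_1,1)}\log\frac1{|\zeta-\zeta_1|}\;g^*\omega .
\]
If $A<\hbar$, then $J\leq CA$ by Theorem \ref{th:gromov}(a). Otherwise we
use Proposition \ref{pr:schwarz}, which gives $|g'|\leq R:=e^{C(1+A)}$ on
$D(\zeta_1,1)$. Then
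\[
 J\leq A\log R+R^2\int_{|\zeta|<1/R}\log\frac1{R|\zeta|}
 =A\log R+\frac\pi2\leq C(A+A^2).
\]
\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Construction of the entire curve}\label{ss:iteration}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We prove Theorem \ref{th:main}(i). Let $M$ be Diophantine, and let $K$ be
given by Theorem \ref{th:extension} for $r_0=1/2$. In this subsection $C$
depends only on $(M,\omega)$. We choose a large number $\gamma\geq2$,
specified in Lemma \ref{lem:Q}, and put
\[ p=\max(40,\,4K^2\gamma^2). \]
Both depend only on $(M,\omega)$. Then we take $L_0$ large, depending also
on the jets, and put $L_j=(1+2/p)^jL_0$. Note that $(1+2/p)^{p-8}\geq4$.

We construct holomorphic maps $f_j:\D_{e^{L_j}}\to M$ and $P_j:N\to\D_2$
with
\[ f_j\circ P_j=\jmath\ \text{ on }S,\qquad\Area(f_j)\leq L_j^{p-1}. \]
For $j=0$ they are given by Proposition \ref{pr:start}. Suppose that $f_j$
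and $P_j$ are constructed, and put
\[
 L=L_j,\qquad k=\lfloor\gamma L^{p/2-1}\rfloor,\qquad m=Kk,\qquad
 \rho=10\sqrt{L/k}.
\]
In the cylinder $\{0\leq\Re\zeta\leq L/3\}\subset\C/2\pi i\Z$ choose a
$\rho/2$-dense grid of at most $k/2$ points, and let $W$ be its image under
the exponential map. Rescale $f_j$ to the unit disc, and apply case (II) of
Theorem \ref{th:extension} to the divisor $(P_j)_*S$ and the set $W$, with
$r=e^{-L/2}$ and $\delta=2L/p$. The hypotheses hold when $L_0$ is large.
Rescaling the new disc to radius $e^{L_{j+1}}$, we obtain a map $f_{j+1}$
and a function $\iota(z)=ze^{x(z)}$ on $\D_{e^{L/2}}$, with
$|x|\leq m^{-4}$, such that
\begin{gather}
 \Area(f_{j+1})\leq3L^{p-1}+K^2\gamma^2L^{p-2}(1+2L/p)
 \leq4L^{p-1}\leq L_{j+1}^{p-1},\label{eq:area}\\
 U_{f_{j+1}}(\iota(a))\leq U_{f_j}(a)+m^{-2}\qquad(a\in W).\label{eq:pinned}
\end{gather}
Put $P_{j+1}=\iota\circ P_j$. Then $f_{j+1}\circ P_{j+1}=\jmath$ on $S$.
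Also $|P_{j+1}|<2$, because $|P_0|\leq1$ and the sum of the numbers
$m^{-4}$ over all steps is small.

It remains to control $f_j$ on a fixed disc as $j\to\infty$. For
$\sigma\geq0$ put
\[
 \varphi_j(s)=L_j^p\Big(\frac{24\,(s-\sigma)_+}{L_j}\Big)^8,\qquad
 Q_j(\sigma)=\sup_z\big(U_{f_j}(z)-\varphi_j(\log|z|)\big).
\]

\begin{lemma}\label{lem:Q}
If $\gamma$ and $L_0$ are large enough, then
$Q_{j+1}(\sigma)\leq Q_j(\sigma)+1/L_j$ whenever $L_j\geq4\sigma$.
\end{lemma}

\begin{pf}
Write $L=L_j$ and $U=U_{f_{j+1}}$. Since $\varphi_{j+1}\geq2\varphi_j$, it
suffices to bound the supremum of $U(z)-2\varphi_j(\log|z|)$. By
\eqref{eq:area},
\[
 U\leq T_{f_{j+1}}(e^{L_{j+1}})\leq T_{f_{j+1}}(e^\sigma)+8L^p
 \leq\max_{|z|=e^\sigma}U+8L^p,
\]
whereas $\varphi_j(s)\geq256L^p$ for $s\geq L/3$. Together with the maximum
principle in $\D_{e^\sigma}$, this shows that the supremum is attained at a
point $e^{\zeta_0}$ with $\sigma\leq\Re\zeta_0\leq L/3$.

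Choose $a\in W$ such that $\iota(a)=e^{\zeta_1}$ with
$|\zeta_1-\zeta_0|\leq\rho$. Put $s_1=\Re\zeta_1$ and
$X=(s_1-\sigma)_+/L\leq1$. We apply Lemma \ref{lem:sampling} to the map
$f_{j+1}(e^\zeta)$ and the functions $U(e^\zeta)$ and
$2\varphi_j(\Re\zeta)$. As $(\rho/L)^2\leq C\gamma^{-1}L^{-p/2}$, we can
take
\[
 \mu=C\rho^2L^{p-2}(X+\rho/L)^6\leq C\gamma^{-1}L^{p/2}X^6+CL^{-p}.
\]
Now $L^{p/2}X^6=(L^pX^8)^{3/4}(L^{-p})^{1/4}\leq L^pX^8+L^{-p}$ and
$(L^{p/2}X^6)^2\leq L^pX^8$. So the error term of Lemma \ref{lem:sampling}
is at most $C\gamma^{-1}\varphi_j(s_1)+CL^{-p}$. The constant does not
depend on $p$ or $\gamma$, and we choose $\gamma$ with $C\gamma^{-1}\leq1$.
Using \eqref{eq:pinned}, we obtain
\begin{align*}
 Q_{j+1}(\sigma)&\leq U(\iota(a))-\varphi_j(s_1)+CL^{-p}\\
 &\leq Q_j(\sigma)+\varphi_j(\log|a|)-\varphi_j(s_1)+m^{-2}+CL^{-p}.
\end{align*}
Finally, $|\varphi_j(\log|a|)-\varphi_j(s_1)|\leq CL^{p-1}m^{-4}\leq
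CL^{3-p}$. For large $L$ the errors add up to less than $1/L$.
\end{pf}

Given $\sigma\geq0$, let $i$ be the first index with $L_i\geq4\sigma$. We
may assume that $\sum1/L_j\leq1$. For all $j\geq i$, Lemma \ref{lem:Q}
gives
\[
 T_{f_j}(e^\sigma)\leq Q_j(\sigma)\leq Q_i(\sigma)+1
 \leq T_{f_i}(e^{L_i})+1\leq T_{f_i}(1)+L_i^p+1 .
\]
The case $\sigma=0$ shows that the numbers $T_{f_j}(1)$ are bounded. Since
$L_i\leq\max(L_0,8\sigma)$, we conclude that
\[ T_{f_j}(e^\sigma)\leq C'(1+\sigma)^p\qquad(j\geq i), \]
with $C'$ independent of $j$ and $\sigma$.

In particular, the areas of the $f_j$ are bounded on each compact subset of
$\C$. As $M$ has no rational curves, Theorem \ref{th:gromov}(c) yields a
subsequence converging locally uniformly to an entire curve $f_\infty$,
with $T_{f_\infty}(r)=O((\log r)^p)$. We may assume that the $P_j$ converge
to a function $P_\infty$. Then $f_\infty\circ P_\infty=\jmath$ on $S$.

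Let $P$ be a polynomial, of degree $d\geq1$, which equals $P_\infty$ on
$S$. The entire curve $f=f_\infty\circ P$ has the prescribed jets. The area
of $f_\infty$ on $\D_r$ is at most
$T_{f_\infty}(r^2)/\log r=O((\log r)^{p-1})$. For large $r$, the area of
$f$ on $\D_r$ is at most $d$ times the area of $f_\infty$ on
$\D_{r^{d+1}}$. Hence $T_f(r)=O((\log r)^p)$, and Theorem \ref{th:main} is
proved. $\blacksquare$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix on deformations of discs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Here we construct the frames and deformations used in
Section \ref{s:extension}. Parts (a) and (b) below are known; compare
\cite{BR,I,LSWZ,OA3}. We rely on two results.

The first is a theorem of Forstneri\v c \cite[Theorem 1.2]{F}. The graph of
a continuous map $\overline\D\to M$ which is holomorphic in $\D$ has a
neighbourhood in $\C\times M$ which is biholomorphic, over $\C$, to an open
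subset of a holomorphic vector bundle over a neighbourhood of
$\overline\D$. Such a bundle is trivial.

The second is the classical factorization theorem (see \cite{CG}). A
positive definite Hermitian matrix function of H\"older class $C^\alpha$ on
$\partial\D$, where $0<\alpha<1$, can be written as $A^*A$, with $A$ and
$A^{-1}$ holomorphic in $\D$ and of class $C^\alpha$ on $\overline\D$.

Let $f:\overline\D\to M$ be Lipschitz, and holomorphic in $\D$. Call a
section of $f^*TM$ {\bf regular} if it is holomorphic in $\D$ and of class
$C^{3/4}$ on $\overline\D$.

\begin{proposition}\label{pr:frames}
Let $Z$ be a finite effective divisor in $\D$.
\begin{itemize}
\item[(a)] There is a frame of regular sections which is orthonormal on
$\partial\D$. Its Gram matrix has determinant $1$ on $\overline\D$.
\item[(b)] A regular section $V$ vanishing on $Z$ is the initial velocity
of a holomorphic family of discs $f_t$, starting at $f$, with $f_t=f$ on
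$Z$.
\item[(c)] A regular section $V$ such that $V-zf'$ vanishes on $Z$ is the
initial velocity of a holomorphic family $f_t$, starting at $f$, with
$f_t(e^{-t}z)=f(z)$ on $Z$.
\end{itemize}
In (b) and (c), the function $|f_t'|^2$ and its derivatives in $t$ of order
at most two are $O((1-|z|)^{-1/2})$, so the integrals of
Section \ref{s:extension} can be differentiated under the integral sign. At
$t=0$,
\begin{equation}\label{eq:variations}
 \partial_t|f_t'|^2=\partial_z\langle V,f'\rangle,\qquad
 \Delta_t|f_t'|^2=\Delta|V|^2 .
\end{equation}
\end{proposition}

\begin{pf}
By Forstneri\v c's theorem, $f(z)=\Psi(z,F(z))$. Here
$F:\overline\D\to\C^n$ is Lipschitz and holomorphic in $\D$, and $\Psi$ is
holomorphic near the graph of $F$ and locally biholomorphic in the second
variable. The derivative $\Psi_2$ in that variable trivializes $f^*TM$.
Factoring the matrix of the metric on $\partial\D$, we obtain a regular
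frame $e$ which is orthonormal there. The determinant of its Gram matrix is
a constant multiple of $|\Omega^{n/2}(e_1,\dots,e_n)|^2$. So its logarithm
is harmonic and vanishes on $\partial\D$. This proves (a).

For (b), write $V=\Psi_2v$ and put $f_t=\Psi(z,F+tv)$.

For (c), let $q$ be the monic polynomial with divisor $Z$, and write
$F=F_0+qF_1$, where $F_0$ is a polynomial. For $v$ holomorphic in $\D$ and
of class $C^{3/4}$ on $\overline\D$, put
\[
 f_t(z)=\Psi\big(e^tz,\ F_0(e^tz)+q(e^tz)(F_1(z)+tv(z))\big).
\]
Then $f_t(e^{-t}z)=f(z)$ on $Z$. The initial velocity is $V_0+q\Psi_2v$,
where $V_0$ is regular and $V_0-zf'=-q\Psi_2(zF_1')$. Since $V-V_0$ is
regular and vanishes on $Z$, a suitable $v$ gives the velocity $V$.

The bound on the derivatives follows from the Cauchy estimate
$|v'|=O((1-|z|)^{-1/4})$. For \eqref{eq:variations}, let $u(z,t)$ be the
pull-back of a local K\"ahler potential. Then $|f_t'|^2=u_{z\bar z}$,
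$\langle V,f'\rangle=u_{t\bar z}$ and $|V|^2=u_{t\bar t}$.
\end{pf}

\end{document}
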